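\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\pt}{\mathsf{p}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\vir}{\mathsf{vir}}
\newcommand{\Rel}{\mathsf{Rel}}
\newcommand{\Abs}{\mathsf{Abs}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\wt}{\operatorname{wt}}
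\newcommand{\im}{\operatorname{Im}}
\newcommand{\SL}{\mathrm{SL}}

\title{Automorphy of the descendent Gromov--Witten theory\\ of an Enriques surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the descendent Gromov--Witten potentials of an Enriques surface, in every genus and summed over all curve classes, are logarithmic quasimodular forms for the orthogonal group of the Enriques lattice of signature $(2,10)$, and that they satisfy a holomorphic anomaly equation. This was conjectured by Oberdieck and Williams. The main step is a duality: the expansion of the potentials at the second cusp is the Gromov--Witten theory of an orbifold rational elliptic surface with discrete torsion. On this orbifold both the poles and the missing symmetry come from a single rational curve.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

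\subsection{State of the art}
Let $Y$ be an Enriques surface, let $L=H^2(Y,\BZ)/\text{torsion}\cong U\oplus E_8(-1)$, and let
\[ \CD=\{z\in L_{\BC}\ |\ \im z \text{ lies in the positive cone}\} \]
be the tube domain. We write $e(x)=e^{2\pi i x}$, let $\pt$ be the class of a point, and let $\deg$ denote the complex cohomological degree. For $n\geq 1$ the descendent potentials of $Y$ are the formal series
\begin{equation}\label{potential}
\sF_g\big(\tau_{k_1}(\gamma_1)\cdots\tau_{k_n}(\gamma_n)\big)
=\sum_{\beta\in L} e(\beta\cdot z)\int_{[\Mbar_{g,n}(Y,\beta)]^{\vir}}\prod_i \ev_i^{\ast}(\gamma_i)\psi_i^{k_i}.
\end{equation}
Domain curves are connected throughout.

For a K3 surface the primitive descendent invariants assemble into quasimodular forms in one variable \cite{MPT}. These satisfy a holomorphic anomaly equation \cite{OP1}, which Oberdieck \cite{ObK3} turned into a method for computing them. This modularity involves only one direction in the K\"ahler cone. For an Enriques surface the ordinary virtual class does not vanish, and mirror symmetry predicts more: the full sum \eqref{potential} should be automorphic in all ten variables.

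Two results in this direction are known, both due to Oberdieck \cite{ObEn}. The first is the Klemm--Mari\~no formula for the Hodge integrals $\int\lambda_{g-1}$. In genus $1$ it identifies the potential with $-\frac18\log\Phi$, where
\[ \Phi(z)=\prod_{\beta>0}\left(\frac{1-e(\beta\cdot z)}{1+e(\beta\cdot z)}\right)^{8a(\beta^2/2)},\qquad \sum_n a(n)q^n=\prod_{n\geq1}\frac{(1+q^n)^8}{(1-q^n)^8}, \]
is the automorphic form of Borcherds \cite{Bor}. The second says that the part of \eqref{potential} of fixed degree over the base of an elliptic fibration is a quasi-Jacobi form for $\Gamma_0(2)$.

Oberdieck and Williams \cite{OW} developed a theory of quasimodular forms for orthogonal groups. Their main conjecture is that all the series \eqref{potential} are components of logarithmic quasimodular forms for the group
\[ \Gamma=\mathrm{O}^+(M),\qquad M=U\oplus L(2)=U\oplus U(2)\oplus E_8(-2). \]
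The convergence theorems for formal Fourier--Jacobi series, such as \cite{BR,Pol}, do not apply here. The reason is that the quasi-Jacobi forms above have poles at the second cusp of $\Gamma_0(2)$, and the order of the poles grows with the degree.

\subsection{The main theorem}
The group $\Gamma$ acts on $\CD$, and it acts in each weight $k$ on functions with values in multilinear forms on $L_{\BC}$, see Section~\ref{subsec:group}. The form $\Phi$ has weight $4$ and a character $\chi$. It vanishes to first order along the mirrors of the $(-2)$-vectors of $M$ and nowhere else.

Fix $g$, the $k_i$ and the degrees of the $\gamma_i$. Take $\gamma_i=1$ or $\gamma_i=\pt$ in degrees $0$ and $2$, and let the remaining $r$ classes vary in $L_{\BC}$. Then \eqref{potential} is a series $\sF$ with values in $r$-linear forms. We say that $\sF$ has \emph{rank} $r$ and \emph{weight}
\begin{equation}\label{weight} k=2g-2+\sum_{i=1}^n\deg(\gamma_i). \end{equation}
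Potentials of negative weight vanish. The basic example is $\xi=\sF_1(\tau_0(-))$, of weight $1$ and rank $1$. We view it as a vector in $L_{\BC}$ by means of the intersection form.

For $\lambda\in L_{\BC}$ define $U_\lambda\in\mathrm{End}(H^{\ast}(Y))$ by $U_\lambda(1)=0$, $U_\lambda(\pt)=\lambda$, and $U_\lambda(D)=(\lambda\cdot D)1$ for $D\in L_{\BC}$. With $\tau_I=\prod_{i\in I}\tau_{k_i}(\gamma_i)$, set
\begin{equation}\label{HAE}
\begin{aligned}
\sL_\lambda\sF_g(\tau_I)={}&2\,\sF_{g-1}\big(\tau_I\tau_0(1)\tau_0(\lambda)\big)
+2\sum_{\substack{g=g_1+g_2\\ I=I_1\sqcup I_2}}\sF_{g_1}\big(\tau_{I_1}\tau_0(1)\big)\sF_{g_2}\big(\tau_{I_2}\tau_0(\lambda)\big)\\
&-2\sum_{i\in I}\sF_g\big(\tau_{I\setminus i}\,\tau_{k_i+1}(U_\lambda\gamma_i)\big).
\end{aligned}
\end{equation}
This defines commuting derivations of the algebra generated by the potentials (Lemma~\ref{lemma:Taylor}). Finally, consider the non-holomorphic vector
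\[ \nu=\frac{\im z}{4\pi(\im z)^2}. \]

\begin{thm}\label{thm:main}
Let $\sF$ be a descendent potential of $Y$ of weight $k\geq0$ and rank $r$.
\begin{enumerate}[itemsep=0pt]
\item[(i)] The series $\Phi^k\,\sF$ converges to a holomorphic function on all of $\CD$.
\item[(ii)] The completion $\exp(\sL_\nu)\sF=\sum_{i=0}^k\frac{1}{i!}\sL_\nu^i\sF$ is invariant under $\Gamma$ in weight $k$.
\item[(iii)] There are holomorphic modular forms $A_i$ for $\Gamma$ of weight $5(k-i)$, rank $r+i$ and character $\chi^{k-i}$ such that
\[ \sF=\sum_{i=0}^{k}\frac{A_i(\xi,\ldots,\xi,-)}{\Phi^{k-i}},\qquad \xi=-\frac{\partial\log\Phi}{16\pi\sqrt{-1}}, \]
where $\xi$ is inserted $i$ times in $A_i$.
\end{enumerate}
\end{thm}

In the terminology of \cite{OW}, the potential $\sF$ is a logarithmic quasimodular form of weight $k$ and rank $r$, and \eqref{HAE} is its holomorphic anomaly equation. Hence Theorem~\ref{thm:main} proves the main conjecture stated in the introduction of \cite{OW}, including the bound on the order of the poles.

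For example, the virtual counts of genus $g\geq2$ curves through $g-1$ points of $Y$ are the Fourier coefficients of a quasimodular form of weight $4g-4$. By (iii) each potential lies in a finite-dimensional space which depends only on $k$ and $r$. It is therefore determined, in all curve classes, by finitely many invariants.

\begin{rmk}
The proof applies equally to integrals of arbitrary tautological classes on $\Mbar_{g,n}$. Oberdieck and Williams also formulate their conjecture for the Gromov--Witten classes in $H^{\ast}(\Mbar_{g,n})$ themselves. We do not prove this refinement, because the results on Jacobi forms that we quote from \cite{OP2,ObEn} are numerical.
\end{rmk}

\subsection{The second cusp}
Let $R\to\p^1$ be a general rational elliptic surface with section $B$ and fiber class $F$. Let $Y^\vee$ be the orbifold obtained from $R$ by taking the square root of two smooth fibers. It has $c_1=0$. In Section~\ref{sec:duality} we construct a class $\alpha\in H^2(Y^\vee,\BZ_2)$, and we count a stable map $C\to Y^\vee$ with the sign $(-1)^{\alpha[C]}$.

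Write $L=\BZ s\oplus\BZ f\oplus E_8(-1)$ with $s^2=f^2=0$ and $s\cdot f=1$, where $f$ is the class of a half-fiber of an elliptic fibration. We identify $H^{\ast}(Y,\BQ)$ with $H^{\ast}(R,\BQ)=H^{\ast}(Y^\vee,\BQ)$ by the isometry
\begin{equation}\label{identification} s=2B+F,\qquad f=F/2,\qquad E_8(-1)=\{B,F\}^{\perp}. \end{equation}
For $V=Y$ or $Y^\vee$, and $2g-2+n>0$, let $\Omega^V_g(\gamma_1,\ldots,\gamma_n)$ be the sum over all $\beta$ of the Gromov--Witten classes of $V$, weighted by $e(\beta\cdot z)$. Its coefficients lie in $H^{2k}(\Mbar_{g,n})$, with $k$ as in \eqref{weight}. For a series $\phi$ of quasi-Jacobi forms we let $\phi^\vee$ be its expansion at the second cusp of $\Gamma_0(2)$, see Section~\ref{subsec:Jacobi}.

\begin{thm}\label{thm:duality}
For every tautological class $\kappa$ on $\Mbar_{g,n}$ we have
\[ \left(\int\kappa\,\Omega^Y_g(\gamma_1,\ldots,\gamma_n)\right)^{\vee}=\int\kappa\,\Omega_g^{Y^\vee}(\gamma_1,\ldots,\gamma_n). \]
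\end{thm}

Unlike a general Enriques surface, $Y^\vee$ contains curves of negative square. Let $\rho(v)=v+2(v\cdot B)B$ be the reflection in $B$, acting trivially on $1$ and $\pt$, and let $x=e(B\cdot z)$. Every class in $H^2(R,\BZ)$ is of the form $\beta+iB$ with $\beta\in B^\perp$ and $i\in\BZ$. So we can expand in the monomials $e(\beta\cdot z)$, $\beta\in B^\perp$, with Laurent series in $x$ as coefficients.

\begin{thm}\label{thm:reflection}
Each coefficient of $\Omega_g^{Y^\vee}(\gamma_1,\ldots,\gamma_n)$ in this expansion lies in
\[ (1-x^2)^{-k}\,H^{2k}(\Mbar_{g,n})[x,x^{-1}] \]
and is invariant under the substitution $(x,\gamma_i)\mapsto(x^{-1},\rho\gamma_i)$.
\end{thm}

Under the duality, the pole at $x=1$ becomes the zero divisor of $\Phi$, and $\rho$ becomes the inversion $z\mapsto-z/z^2$ of $\CD$. This is the symmetry that cannot be seen on $Y$ itself.

\subsection{Related work}
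In physics, Schimannek \cite{Sch} relates the expansions of the partition function of a genus one fibered threefold at different cusps to twisted versions of the Jacobian fibration. Multiple fibers are excluded there. Theorem~\ref{thm:duality} is a statement of this kind for double fibers.

The strategy for Theorem~\ref{thm:reflection}, a degeneration to a semisimple local model, is the one used for simple flops in \cite{ILLW}. Our convergence argument is modelled on that of Pollack for Siegel modular forms \cite{Pol}. The use of $\partial\log\Phi$ in place of the Eisenstein series $G_2$ is taken from \cite{GKMW,OW}.

\subsection{Plan of the paper}
Section~\ref{sec:background} collects the results that we quote, and reduces Theorem~\ref{thm:main} to series without anomaly. Section~\ref{sec:relative} expresses relative Gromov--Witten classes through absolute ones. We prove Theorem~\ref{thm:duality} in Section~\ref{sec:duality} and Theorem~\ref{thm:reflection} in Section~\ref{sec:reflection}. Section~\ref{sec:convergence} contains the convergence argument and the proof of Theorem~\ref{thm:main}.

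\section{Background}\label{sec:background}

\subsection{The orthogonal group}\label{subsec:group}
Write vectors of $M$ as $(m_1,m_2,\lambda)$, of square $2m_1m_2+2\lambda^2$, and set $Z(z)=(-z^2,1,z)$. The action of $\gamma\in\mathrm{O}^+(M_{\BR})$ on $\CD$ is defined by $\gamma Z(z)=j(\gamma,z)Z(\gamma z)$. The matrix $J(\gamma,z)=j(\gamma,z)\,d\gamma_z$ is an isometry of $L_{\BC}$, and $(\im\gamma z)^2=|j|^{-2}(\im z)^2$. For a function $G$ with values in $r$-linear forms we set
\[ (G|_k\gamma)(z)(v_1,\ldots,v_r)=j(\gamma,z)^{-k}\,G(\gamma z)(Jv_1,\ldots,Jv_r). \]
The group $\Gamma$ contains the translations by $L$, the group $\mathrm{O}^+(L)$, and the $(-2)$-reflection $\iota$ which exchanges $m_1$ and $m_2$. We have $\iota(z)=-z/z^2$.

\begin{lemma}\label{lemma:generators}
These elements, together with $-1$, generate $\Gamma$.
\end{lemma}
\begin{proof}
The stabilizer of $(1,0,0)$ is $L\rtimes\mathrm{O}^+(L)$. So it suffices to move any $v\in\Gamma\cdot(1,0,0)$ to $(1,0,0)$ by the given elements. Choose $v$ in its orbit such that $|m_2|$ is non-zero and minimal. Then $v=m_2Z(y)$ for some $y\in L_{\BQ}$. By minimality, no translate of $y$ has $0<|y^2|<1$. If $y\in L$ we translate to $y=0$ and are done.

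Otherwise let $f'\in L$ be primitive isotropic with $y\cdot f'\notin\BZ$, and translate so that $0<|y\cdot f'|\leq\frac12$. Translation by $f'$ changes $y^2$ by $2y\cdot f'$. This forces $|y\cdot f'|=\frac12$ and $y^2\in\BZ$. Since the isotropic vectors span $L$, we get $2y\in L$. Then $m_2$ and $m_1=-m_2y^2$ are both even, which contradicts $v\cdot M=\BZ$.
\end{proof}

Write $z=\tau s+\sigma f+\zeta$ with $\zeta\in E_8(-1)_{\BC}$, and set $q=e(\tau)$. We embed $\SL_2(\BR)$ in $\mathrm{O}^+(M_{\BR})$ by letting $\gamma=\binom{a\ b}{c\ d}$ act on the linear coordinates $(m_1,m_2,\tau,\sigma,\zeta)$ by
\[ (m_1,m_2,\tau,\sigma,\zeta)\mapsto\big(am_1-2b\sigma,\ c\tau+dm_2,\ a\tau+bm_2,\ d\sigma-\tfrac c2m_1,\ \zeta\big). \]
Then $\Gamma_0(2)\subset\Gamma$. We have $j=c\tau+d$ and
\[ \gamma(\tau,\sigma,\zeta)=\left(\frac{a\tau+b}{c\tau+d},\ \sigma+\frac{c\zeta^2}{2(c\tau+d)},\ \frac{\zeta}{c\tau+d}\right). \]
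This action is defined on the whole region $\{\im\tau>0\}$. For $a\in E_8(-1)_{\BC}$ let
\[ t_a(v)=v+(v\cdot f)a-(v\cdot a)f-\tfrac12a^2(v\cdot f)f \]
be the Eichler transvection. The second cusp of $\Gamma_0(2)$ is reached by the matrix
\[ \sS=\begin{pmatrix}0&-1/2\\2&0\end{pmatrix},\qquad (2\tau,\zeta)\mapsto\left(-\frac1{2\tau},\frac{\zeta}{2\tau}\right). \]
Let $T_v$ be the translation by $v$, and let $\lambda\in E_8(-1)$. Since $B=s/2-f$, conjugation $\gamma\mapsto\sS\gamma\sS^{-1}$ acts by
\begin{equation}\label{conjugation}
\rho\mapsto\iota,\qquad t_{2\lambda}\mapsto T_\lambda,\qquad T_\lambda\mapsto t_{-2\lambda},\qquad T_f\mapsto T_f,\qquad T_{s/2}\mapsto\begin{pmatrix}1&0\\-2&1\end{pmatrix}.
\end{equation}

The character $\chi$ of $\Phi$ is trivial on $L\rtimes\mathrm{O}^+(L)$ by the product formula. It is trivial on $\Gamma_0(2)$, because the limit of $\Phi$ for $\sigma\to i\infty$ is the modular form $\eta(\tau)^{16}/\eta(2\tau)^8$. We have $\chi(\iota)=-1$, because $\Phi$ has a simple zero on the mirror of $\iota$.

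\subsection{Quasi-Jacobi forms}\label{subsec:Jacobi}
For a series $G=\sum_\beta c(\beta)e(\beta\cdot z)$ we let $G_m$ be the sum of the terms with $\beta\cdot f=m$. It is a series in $(\tau,\zeta)$ times $e(m\sigma)$, and we always include this factor in a Jacobi form of index $m$. We allow poles at the cusps, and finite index subgroups of the Jacobi group.

A quasi-Jacobi form $\phi$ is the constant term of a unique \emph{completion} $\widehat\phi$. This is a polynomial in
\[ \frac{1}{8\pi\im\tau}\quad\text{and}\quad a(z)=\frac{\im\zeta}{\im\tau} \]
with holomorphic coefficients, which transforms like a Jacobi form \cite[Sec.~1]{OP2}. Differentiation in the first variable defines the derivation $\frac{d}{dG_2}$. If $\phi$ has weight $k$, we define
\[ \phi^\vee=\text{constant term of }\widehat\phi\,|_k\sS. \]
The map $\phi\mapsto\phi^\vee$ is a ring homomorphism, and we apply it to series term by term. If $C$ is a quasimodular form of weight $k$ for $\SL_2(\BZ)$, then
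\begin{equation}\label{dual of C} C(2\tau)^\vee=C(2\tau),\qquad C(\tau)^\vee=2^kC(4\tau). \end{equation}

\subsection{Gromov--Witten theory}
The space $\Mbar_{0,0}(Y,\beta)$ has virtual dimension $-1$. Hence in genus $0$ only constant maps contribute, and in \eqref{potential} we may use the $\psi$-classes of $\Mbar_{g,n}$. A general Enriques surface has no $(-2)$-curves, so the potentials are supported on the closed positive cone. They are equivariant under the monodromy group, which is $\mathrm{O}^+(L)$, see \cite[Sec.~3]{ObEn}. Set $\wt(s)=1$, $\wt(f)=-1$, and $\wt=0$ on $E_8(-1)$.

\begin{thm}[Oberdieck {\cite[Thm.~1.1 and 4.3]{ObEn}}]\label{thm:Ob}
We have $\xi=-\frac{1}{16\pi i}\partial\log\Phi$. If $\sF$ is a potential of weight $k$, then $\sF_m(v_1,\ldots,v_r)$ is a quasi-Jacobi form for $\Gamma_0(2)$ of index $m$ and weight $k+\sum_i\wt(v_i)$. Moreover $\frac{d}{dG_2}\sF=\sL_f\sF$.
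\end{thm}

\begin{thm}[Oberdieck--Pixton {\cite{OP1}, \cite[Sec.~5.3]{OP2}}]\label{thm:OP}
\leavevmode
\begin{enumerate}[itemsep=0pt]
\item[(a)] The generating series $\mathcal{C}_g(\delta_1,\ldots,\delta_n)(\tau)$ of Gromov--Witten classes of an elliptic curve is quasimodular for $\SL_2(\BZ)$, of weight $2g-2+2\sum_i\deg\delta_i$.
\item[(b)] Let $E\subset R$ be a smooth fiber. Integrate a tautological class against the relative Gromov--Witten classes of $(R,E)$, and sum with weights $e(\beta\cdot z)$ over all $\beta$ with $\beta\cdot F=d$. The result is $\eta(2\tau)^{-12d}$ times a quasi-Jacobi form for $\SL_2(\BZ)$ in the variables $(2\tau,\zeta)$, of $E_8$-index $d$.
\end{enumerate}
\end{thm}
In particular, the series in (b) satisfies $\phi^\vee=(-1)^d\phi$.

\subsection{Removing the anomaly}
Starting from the potentials and the intersection form, take tensor products, permute slots, and contract slots. Let $\CT_{k,r}$ be the span of the resulting series of total weight $k$ and rank $r$. It vanishes unless $k\geq0$ and $k\equiv r$ mod $2$. By the splitting axiom it contains all series $\int\kappa\,\Omega_g^Y$ of this weight and rank with $\kappa$ tautological.

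\begin{lemma}\label{lemma:Taylor}
Formula \eqref{HAE} defines commuting derivations $\sL_\lambda$, and hence a map $\sL:\CT_{k,r}\to\CT_{k-1,r+1}$. We have $\sL_\lambda\xi=\lambda$. Every $\sF\in\CT_{k,r}$ can be written as
\[ \sF=\sum_{i=0}^kG^{(i)}(\xi,\ldots,\xi,-)\quad\text{with}\quad G^{(i)}\in\CT_{k-i,r+i},\quad\sL G^{(i)}=0. \]
\end{lemma}
\begin{proof}
The derivation $\sL_f=\frac{d}{dG_2}$ is well defined. By monodromy so is $\sL_\lambda$ for $\lambda\in\mathrm{O}^+(L)f$, and by linearity for all $\lambda$.

On the partition function $\exp(\sum_g\hbar^{g-1}\sF_g)$ the derivation $\sL_\lambda$ acts as $2\hbar\,\partial_{\tau_0(1)}\partial_{\tau_0(\lambda)}-2V_\lambda$. Here $V_\lambda$ is the linear vector field which replaces $\tau_k(\gamma)$ by $\tau_{k+1}(U_\lambda\gamma)$. The $V_\lambda$ commute because the $U_\lambda$ do, and
\[ [\partial_{\tau_0(1)}\partial_{\tau_0(\lambda)},V_\mu]=(\lambda\cdot\mu)\,\partial_{\tau_0(1)}\partial_{\tau_1(1)} \]
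is symmetric in $\lambda,\mu$. Hence the $\sL_\lambda$ commute.

Since $\sF_1(\tau_1(1))=12/24$, we find $\sL_\lambda\sF_1(\tau_0(\mu))=2\lambda\cdot\mu-\lambda\cdot\mu$. The last claim is now Taylor's formula in $\xi$. Explicitly, let $\Pi=\sum_i\frac{(-1)^i}{i!}\xi^{a_1}\cdots\xi^{a_i}\sL_{a_1}\cdots\sL_{a_i}$, with indices summed over a basis of $L$, and take $G^{(i)}=\frac1{i!}\Pi(\sL^i\sF)$.
\end{proof}

For a function $G$ on $\{\im\tau>0\}$ with values in $r$-linear forms, put
\[ \widetilde G(z)(v_1,\ldots,v_r)=G(z)(t_{a(z)}v_1,\ldots,t_{a(z)}v_r). \]
For $\gamma\in\SL_2(\BR)$ we have $J(\gamma,z)=t_{-c\zeta}\,j^{-\wt}$ and $a(\gamma z)=ja(z)-c\zeta$. Hence $J(\gamma,z)\,t_{a(z)}=t_{a(\gamma z)}\,j^{-\wt}$, which gives
\begin{equation}\label{intertwine}
\widetilde{G|_k\gamma}\,(z)(v_1,\ldots,v_r)=j(\gamma,z)^{-k-\sum_i\wt(v_i)}\,\widetilde G(\gamma z)(v_1,\ldots,v_r).
\end{equation}

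\begin{lemma}\label{lemma:slash}
Let $G\in\CT_{k,r}$ with $\sL G=0$. Then $G_m|_k\gamma=G_m$ for all $\gamma\in\Gamma_0(2)$, and $G_m|_k\sS=G_m^\vee$.
\end{lemma}
\begin{proof}
By \eqref{intertwine} it suffices to show that $\widetilde G_m$ is the completion of $G_m$. Since $\frac{d}{dG_2}G=0$, the difference of the two is a polynomial $P(z,a)$ in $a=a(z)$ with holomorphic coefficients, and $P(z,0)=0$. Both functions are invariant under $z\mapsto t_\lambda z$ for $\lambda$ in a finite index sublattice of $E_8(-1)$. For $\widetilde G_m$ this follows from monodromy equivariance. Hence $P(z,-\lambda)=P(t_\lambda z,0)=0$ for all such $\lambda$, so $P=0$.
\end{proof}

\section{Relative classes}\label{sec:relative}

\subsection{Discrete torsion}\label{subsec:torsion}
Let $C$ be a twisted curve with untwisted markings. The total space of its versal deformation retracts onto $C$. So the smooth fibers specialize to a fundamental class $[C]$ in the second homology of the stack $C$. For an orbifold $V$ and $\alpha\in H^2(V,\BZ_2)$, the sign $(-1)^{\alpha[C]}$ is then a locally constant function on the moduli space of twisted stable maps to $V$. We multiply the virtual class by it.

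We use the degeneration formula for orbifolds \cite{AF}. It is an identity of virtual classes, so such a sign can be inserted. Suppose that $\alpha$ restricts to zero on a divisor $D$, and degenerate $V$ to the normal cone of $D$. Lift $\alpha$ to $H^2(V,D;\BZ_2)$. The projective bundle maps into $D$, so the sign can be computed on the part of the curve which lies in $V$, using its relative fundamental class. Hence the sign only modifies the contribution of $(V,D)$.

\subsection{Relative in terms of absolute}
Let $V$ be a projective orbifold surface, possibly with a class $\alpha$ as above. Let $D\subset V$ be a smooth divisor with normal bundle $N$, of one of the following two types:
\begin{enumerate}[itemsep=0pt]
\item[(a)] $D$ is an elliptic curve and $N$ is trivial;
\item[(b)] $D=[\p^1/\BZ_2]$ and $N$ is the pullback of $\CO(1)$ from the coarse space.
\end{enumerate}
We call $\p(N\oplus\CO)$, relative to the section at infinity, the \emph{cap}.

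Fix a genus $g$, a degree $d=\beta\cdot D$, untwisted classes $\gamma=(\gamma_1,\ldots,\gamma_n)$, and relative conditions $\eta=((\mu_1,\delta_1),\ldots,(\mu_\ell,\delta_\ell))$ with $\delta_i\in H^{\ast}_{\mathrm{orb}}(D)$. Assume $n+\ell\geq1$ and $\sum_i\mu_i\leq d$. We define two generating series over these $\beta$, with values in $H^{\ast}(\Mbar_{g,n+\ell})$. In unstable cases this space is read as a point.
\begin{itemize}[itemsep=0pt]
\item $\Rel_{g,d}(\gamma|\eta)$ is the series of relative classes of $(V,D)$. The remaining $d-\sum_i\mu_i$ relative points have contact order $1$ and insertion $1$, and they are forgotten.
\item $\Abs_{g,d}(\gamma|\eta)$ is the series of absolute descendent classes of $V$ with insertions $\tau_0(\gamma_i)$ and $\tau_{\mu_i-1}(\delta_i)$. Here $\delta_i$ is pushed forward to $V$.
\end{itemize}
The next lemma is a variant of the triangularity arguments of \cite{FP,MP1}.

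\begin{lemma}\label{lemma:triangular}
There is a rational number $c\neq0$ such that $\Abs_{g,d}(\gamma|\eta)-c\,\Rel_{g,d}(\gamma|\eta)$ is a finite linear combination of series glued from series of the cap and series $\Rel$. These $\Rel$ are smaller in the lexicographic order of $(d,g,n,\ell,\sum_i\mu_i)$. The expression depends only on $(D,N)$, on $g,d,\eta$ and on the restrictions $\gamma_i|_D$. No marked point of a stable factor $\Rel$ is forgotten in the gluing.
\end{lemma}
\begin{proof}
Degenerate $V$ to the union of $V$ and the cap, and move the insertions $\tau_{\mu_i-1}(\delta_i)$ into the cap. Put $w(\mu,\delta)=\mu-1+\deg\delta$, using the orbifold degree. Consider a genus $0$ component in the cap whose markings are the $\tau_{\mu_i-1}(\delta_i)$ with $i\in I$. Suppose that it imposes the conditions $(\mu'_a,\delta'_a)$, $a=1,\ldots,\ell'$, on the side of $V$. Its contribution is a cycle of dimension at least
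\begin{equation}\label{cap dimension} \ell'-1+\sum_aw(\mu'_a,\delta'_a)-\sum_{i\in I}w(\mu_i,\delta_i), \end{equation}
with equality for fiber classes. If $I$ is empty, the pushforward to $\Mbar_{0,\ell'}$ therefore vanishes unless $\ell'=1$ and $(\mu',\delta')=(1,1)$. The relative points attached to such components are the ones that we forget. Every other relative point is attached to a component which is marked or has positive genus, so it survives the stabilization.

A term of the degeneration formula involves only smaller series, unless its part in $V$ is connected, has degree $d$ and genus $g$, and carries all $\gamma_i$. In that case every component in the cap is a genus $0$ curve in a fiber class with one relative point. If two markings lie on the same component, then $\ell$ drops.

Otherwise all these components are contracted by the stabilization, so \eqref{cap dimension} must vanish. The component marked by $(\mu_i,\delta_i)$ then imposes a condition $(\mu',\delta')$ with the same value of $w$. The class $\delta'$ is divisible by $\delta_i$, since both special points lie over the same point of $D$. So either $\mu'<\mu_i$, or $\mu'=\mu_i$ and $\delta'$ is proportional to $\delta_i$.

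In the last case the coefficient is a positive multiple of the invariant $\langle\tau_{\mu_i-1}(\pt)\,|\,(\mu_i)\rangle=1/\mu_i!$ of $(\p^1,\infty)$. This holds also in a twisted sector. There the fiber is $\p^1\times B\BZ_2$, and its normal bundle has no cohomology on a genus $0$ curve with two twisted points.
\end{proof}

\section{The dual orbifold}\label{sec:duality}

\subsection{Two degenerations}
Let $\pi:R\to\p^1$ be a rational elliptic surface with smooth fiber $E=\pi^{-1}(0)$, and let $\Delta$ be a small disc with coordinate $t$. The blow-up $\mathcal R$ of $R\times\Delta$ along $E\times0$ has central fiber $R\cup_E(\p^1\times E)$. The proper transforms of the divisors $\pi=\pm t$ are disjoint, and they meet the central fiber in two fibers of $\p^1\times E$. Taking their square roots gives a degeneration
\[ Y^\vee\rightsquigarrow R\cup_EX^\vee,\qquad X^\vee=[\p^1/\BZ_2]\times E. \]

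Let $\epsilon\in H^1([\p^1/\BZ_2],\BZ_2)$ be the class of the double cover $\p^1$. Fix a non-zero $\theta\in H^1(E,\BZ_2)$, with associated double cover $\widetilde E\to E$. Since $\epsilon$ is trivial at the gluing point, the product $\epsilon\cup\theta$ lifts to $H^2(X^\vee,E;\BZ_2)$. We extend it by zero over $R$, and then to the total space, which retracts onto the central fiber. This defines the class $\alpha$ on $Y^\vee$. The section $B\subset Y^\vee$ degenerates to $B\cup([\p^1/\BZ_2]\times\mathrm{point})$, where $\alpha$ vanishes. Hence
\begin{equation}\label{alpha on B} \alpha|_B=0. \end{equation}

The Enriques surface has a parallel degeneration, which was used in \cite{MP2,ObEn}. Choose $R$ with a $2$-torsion section. The double cover of $\mathcal R$ branched along the two divisors is a family of K3 surfaces. The covering involution, composed with translation by the torsion section, acts freely on it. The quotient is a degeneration
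\[ Y\rightsquigarrow R\cup_EX,\qquad X=(\p^1\times E)/\BZ_2, \]
where $\BZ_2$ acts by an involution on $\p^1$ and by a translation on $E$. By deformation invariance, the relative classes of $(R,E)$ are the same in both degenerations.

We identify the rational cohomology of both $X$ and $X^\vee$ with $H^{\ast}(\p^1\times E)$ by pullback. In both degenerations we extend a class $\gamma\in H^{\ast}(R)$ by $1\otimes\gamma|_E$ and restrict to the general fiber. This gives the identification \eqref{identification}. Indeed, the class $2B+F$ extends by a ruling of $X$, and $F/2$ becomes the class of a half-fiber. So these two classes and $E_8(-1)$ are integral on $Y$, and they span $L$ by unimodularity.

In the degeneration formula the monomial $e(\beta\cdot z)$ now splits as $e(\beta_R\cdot z)\,q^{2\beta'\cdot\pt_E}$. Here $\beta'$ is the class on $X$ or $X^\vee$, and $\pt_E$ is the point class of $E$. We form all generating series of $X$, of $X^\vee$ and of the cap $\p^1\times E$ with the weight $q^{2\beta'\cdot\pt_E}$.

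\subsection{Duality for the double fibers}
\begin{prop}\label{prop:X}
The series $\Abs^X_{g,d}(\gamma|\eta)$ are quasimodular, and $(\Abs^X_{g,d})^\vee=\Abs^{X^\vee}_{g,d}$.
\end{prop}
\begin{proof}
Both sides vanish for odd $d$, so let $d=2m$. By the divisor equation we can assume that we are in the stable range. Consider arbitrary insertions $\tau_{k_i}(h_i\otimes\delta_i)$, $i=1,\ldots,n$. Let $I\in H^{\ast}(\Mbar_{g,n})$ be the degree $m$ class of $\p^1$ with insertions $\tau_{k_i}(h_i)$, and put $|\delta|=\sum_i\deg\delta_i$.

Pullback along an isogeny of degree $2$ is $2^{\deg}$ times an isometry of real cohomology. The classes $\mathcal C_g$ are preserved by such isometries, since the monodromy group $\SL_2(\BZ)$ is Zariski dense. The ruled surface $X$ deforms to $\p^1\times(E/\BZ_2)$. So by the product formula its series is
\[ 2^{-|\delta|}\,I\cdot\mathcal C_g(\delta)(\tau). \]
By \eqref{dual of C} and Theorem~\ref{thm:OP}(a), we have to show that the series of $X^\vee$ is
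\begin{equation}\label{goal} 2^{2g-2+|\delta|}\,I\cdot\mathcal C_g(\delta)(4\tau). \end{equation}

Let $\CM=\Mbar_{g,n}(B\BZ_2)$, with untwisted markings. The map $p:\CM\to\Mbar_{g,n}$ is proper and flat of degree $2^{2g-1}$. A map to $E$ contracts all rational curves. Hence the moduli space of maps to $X^\vee$ is the fiber product over $\Mbar_{g,n}$ of the spaces of maps to $[\p^1/\BZ_2]$ and to $E$, compatibly with the obstruction theories. The sign is pulled back from $\CM\times_{\Mbar_{g,n}}\Mbar_{g,n}(E)$. Therefore the series of $X^\vee$ is $p_{\ast}(I'\cdot\Theta)$, where
\begin{itemize}[itemsep=0pt]
\item $I'\in H^{\ast}(\CM)$ is the class of $[\p^1/\BZ_2]$ with insertions $\tau_{k_i}(h_i)$;
\item $\Theta$ is the pushforward to $\CM$ of the sign times $p^{\ast}\big([\Mbar_{g,n}(E)]^{\vir}\cap\prod_i\ev_i^{\ast}\delta_i\big)$.
\end{itemize}

\emph{Step 1: $I'-p^{\ast}I$ is supported on the divisor of curves with a twisted node.} Away from this divisor, a stable map to $[\p^1/\BZ_2]$ is a stable section of $\p(\CO\oplus\epsilon)$, where we view $\epsilon$ as a $2$-torsion line bundle on the curve. Apply virtual localization for the action of $\BC^{\ast}$ on the fibers. We obtain the same graph sum as for $\p^1$, except that the tangent lines at $0$ and $\infty$ are twisted by $\epsilon$. This does not change the edge and node factors, since $c_1(\epsilon)$ is torsion. It does not change the vertex factors either: by Grothendieck--Riemann--Roch, the derived pushforwards of $\epsilon$ and of $\CO$ along the universal curve have the same Chern character.

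The computation takes place in the rational Chow ring. Hence $I'-p^{\ast}I$ is pushed forward from the normalization of the divisor.

\emph{Step 2: $\Theta$ restricts to zero on this normalization.} A twisted node is non-separating, because the markings are untwisted. Cut the curve at the node. Consider the moduli space of double covers of the cut curve together with a map $u$ to $E$. Let $\mathcal N$ be its fourfold cover on which lifts to $\widetilde E$ of the images of the two new markings are chosen.

Let $\Sigma$ be a smoothing of the cut curve, with the two new markings replaced by boundary circles. The lifts trivialize $u^{\ast}\theta$ on $\partial\Sigma$, and so define $\widetilde\theta\in H^1(\Sigma,\partial\Sigma;\BZ_2)$. We obtain a locally constant function $\varsigma=(-1)^{\int_\Sigma\epsilon\cup\widetilde\theta}$ on $\mathcal N$. Where the two lifts are equal, $\varsigma$ is the sign of the glued curve. By the splitting axiom for $E$, the restriction of $\Theta$ is thus a multiple of the pushforward of
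\[ \varsigma\cdot\ev^{\ast}[\Delta_{\widetilde E}]\cdot\prod_i\ev_i^{\ast}\delta_i\cap[\mathcal N]^{\vir}. \]

Consider the involution of $\mathcal N$ which changes the first lift. It fixes $\ev^{\ast}[\Delta_{\widetilde E}]$, since a translation of $\widetilde E$ acts trivially on cohomology. It changes $\int_\Sigma\epsilon\cup\widetilde\theta$ by the monodromy of $\epsilon$ around the first circle, which is non-trivial. So it sends $\varsigma$ to $-\varsigma$, and the pushforward vanishes.

\emph{Step 3: Summing over double covers.} By Steps 1 and 2 we have $p_{\ast}(I'\cdot\Theta)=I\cdot p_{\ast}\Theta$. Over a stable map $u$ to $E$, the degree of $p$ counted with signs can be computed on a smoothing $\Sigma$ of the domain. It is
\[ \frac12\sum_{\epsilon\in H^1(\Sigma,\BZ_2)}(-1)^{\int_\Sigma\epsilon\cup u^{\ast}\theta}=\begin{cases}2^{2g-1}&\text{if }u^{\ast}\theta=0,\\0&\text{otherwise.}\end{cases} \]
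A map with $u^{\ast}\theta=0$ has exactly two lifts to $\widetilde E$, and these have half the degree. Hence $p_{\ast}\Theta=2^{2g-2+|\delta|}\mathcal C_g(\delta)(4\tau)$. This proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:duality}]
By the product formula and Theorem~\ref{thm:OP}(a), the series of the cap $\p^1\times E$ are quasimodular for $\SL_2(\BZ)$ in the variable $2\tau$. So they are fixed by $\phi\mapsto\phi^\vee$. Lemma~\ref{lemma:triangular} gives the same recursion for $(X,E)$ and for $(X^\vee,E)$. By Proposition~\ref{prop:X} and induction, the series $\Rel^X$ are quasimodular and $(\Rel^X)^\vee=\Rel^{X^\vee}$.

Now compare the degeneration formulas for $Y$ and $Y^\vee$. In the second one the sign is carried by the part of the curve in $X^\vee$. The class $\kappa$ splits into tautological classes on the components. By Theorem~\ref{thm:OP}(b), the factor from $(R,E)$ is fixed by $\phi\mapsto\phi^\vee$, since its total degree over $\p^1$ is even. The claim follows.
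\end{proof}

\begin{example}
The index $0$ part of $\sF_1(\tau_0(s))$ is $2G_2(\tau)-2G_2(2\tau)$. Its dual is $8G_2(4\tau)-2G_2(2\tau)$, with constant term $-\frac14$. On $Y^\vee$ this term counts constant maps to the two orbifold fibers with a non-trivial double cover. Each fiber contributes $(s\cdot F)\cdot\frac32\cdot(-\frac1{24})=-\frac18$.
\end{example}

\section{Reflection in a section}\label{sec:reflection}

\subsection{The local model}
The curve $B\subset Y^\vee$ is isomorphic to $[\p^1/\BZ_2]$. Let $P$ be the projective completion of its normal bundle. It is the Hirzebruch surface $\mathbb F_1$ with the square root of two fibers taken, so $P=[\mathbb F_2/\BZ_2]$. Let $H$ be the section at infinity. Then
\[ B^2=-1,\qquad H^2=1,\qquad B\cdot H=0,\qquad c_1(P)=2H. \]
We give the curve class $dH+iB$ the weight $v^dx^i$.

The two orbifold fibers form the twisted sector. Let $e_1,e_2$ be their fundamental classes, of degree $\frac12$. Let $u_i=H\cup e_i$, of degree $\frac32$. We let $\rho$ act on $H^{\ast}_{\mathrm{orb}}(P)$ by $-1$ on $B$ and trivially on its orthogonal complement.

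Call a series of Gromov--Witten classes \emph{good} if each of its $v^d$-coefficients has two properties:
\begin{enumerate}[itemsep=0pt]
\item[(1)] its component in $H^{2c}(\Mbar_{g,n})$ lies in $(1-x^2)^{-c}H^{2c}(\Mbar_{g,n})[x,x^{-1}]$ for every $c$;
\item[(2)] it is unchanged if we replace $x$ by $x^{-1}$ and apply $\rho$ to all insertions.
\end{enumerate}

\begin{prop}\label{prop:local}
The series of descendent classes of $P$ are good, provided each insertion is an untwisted class or one of the $u_i$.
\end{prop}
\begin{proof}
\emph{Step 1: The quantum product.} The small quantum ring is $\BZ_2$-graded by the sector. Its untwisted part is the quantum ring of $\mathbb F_2$, and hence that of $\p^1\times\p^1$. It is generated by $D_1=\frac12(H-B)$ and $D_2=\frac12(H+B)$, with
\[ D_1\star D_1=vx,\qquad D_2\star D_2=v/x. \]

There is an automorphism of $P$ which exchanges the two orbifold fibers. Put $e_\pm=e_1\pm e_2$ and $u_\pm=u_1\pm u_2$. For degree reasons only multiples of $B$ contribute to $D_i\star e_\pm$. Since $H\cdot B=0$, we get
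\[ D_1\star e_\pm=b_\pm u_\pm,\qquad D_2\star e_\pm=(1-b_\pm)u_\pm \]
for some $b_\pm\in x\BQ[[x]]$. A genus $0$ curve with two twisted markings has odd degree over the base exactly when the markings lie on different fibers. So $b_-(x)=b_+(-x)$.

Multiply the two equations by $D_1$ and by $D_2$. Commutativity gives $b_\pm^2=x^2(1-b_\pm)^2$. After possibly exchanging the labels $\pm$, we obtain
\begin{equation}\label{twisted product}
b_\pm=\frac{\pm x}{1\pm x},\qquad H\star e_\pm=u_\pm,\qquad H\star u_\pm=\frac{v(1\pm x)^2}{x}\,e_\pm.
\end{equation}
This determines the product. It is regular for $x\neq0,\pm1$. It is invariant under $(x,\gamma)\mapsto(x^{-1},\rho\gamma)$, because $b_\pm(x^{-1})=1-b_\pm(x)$.

Now replace $e_\pm$ and $u_\pm$ by
\begin{equation}\label{rescaled} (1\pm x)^{1/2}e_\pm,\qquad(1\pm x)^{-1/2}u_\pm. \end{equation}
In this basis the pairing and the grading operator $\mu=\deg-1$ are still constant. Moreover the structure constants have no poles at $x=\pm1$.

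\emph{Step 2: Higher genus.} On each of the two sectors, $H\star$ has the four distinct eigenvalues
\[ \pm\sqrt{v/x}\,(1+x),\qquad\pm\sqrt{v/x}\,(1-x). \]
The projectors onto the eigenspaces are the multiplications by the four idempotents of the untwisted ring. They are regular at $x=\pm1$ in the basis \eqref{rescaled}. Each eigenspace is the sum of an untwisted and a twisted line, both non-degenerate for the pairing. Hence the quantum ring is semisimple.

We apply Teleman's theorem \cite{Tel} over an algebraic closure of the Novikov field. It expresses the Gromov--Witten classes of $P$ as the graph sum of an $R$-matrix $1+\sR_1\psi+\sR_2\psi^2+\ldots$ acting on the quantum ring, where
\[ [\sR_{m+1},2H\star]=(m+\mu)\sR_m. \]
We refer to \cite{PPZ} for the formulas. The operator $\mu$ is skew-adjoint and preserves the sectors, so its diagonal blocks with respect to the eigenspaces vanish.

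The recursion therefore has a unique solution. The off-diagonal blocks of $\sR_{m+1}$ are obtained from $(m+\mu)\sR_m$ by dividing by differences of eigenvalues. The diagonal blocks are those of $-\frac1{m+1}\mu\sR_{m+1}$, and these involve only the off-diagonal blocks of $\sR_{m+1}$. The differences of eigenvalues vanish only at $x=\pm1$, and to order at most one. So $\sR_m$ is rational, is regular for $x\neq0,\pm1$, and has poles of order at most $m$ at $x=\pm1$ in the basis \eqref{rescaled}. By uniqueness it has the same symmetry as the product.

The part of the graph sum in $H^{2c}$ is a polynomial of weighted degree $c$ in the $\sR_m$. Its coefficients are polynomials in the structure constants. This proves (1) and (2) for classes without descendents. As insertions we may allow untwisted classes, $u_\pm$, and $x^{-1}(1\pm x)^2e_\pm$, since these are regular in the basis \eqref{rescaled}.

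\emph{Step 3: Descendents.} By \cite{KM}, inserting $\tau_k(\gamma)$ is the same as inserting
\[ \gamma\,\psi^k+\sum_{l<k}\psi^{k-1-l}\sum_a\langle\tau_l(\gamma),\varphi_a\rangle_0\,\varphi^a, \]
where $\psi$ is the class on $\Mbar_{g,n}$ and $\varphi_a,\varphi^a$ are dual bases. For our $\gamma$ the two-point series have no $v^0$-term. Indeed, $\mathbb F_2$ has no invariants in multiples of its $(-2)$-curve, and $u_\pm$ is supported away from $B$. The divisor equation and the topological recursion relation give
\[ v\tfrac{d}{dv}\langle\tau_l(\gamma),\varphi\rangle_0=\langle\tau_{l-1}(\gamma),H\star\varphi\rangle_0-\langle\tau_{l-1}(H\cup\gamma),\varphi\rangle_0, \]
where $\langle\tau_{-1}(\gamma),\varphi\rangle_0$ denotes the pairing.

Hence the two-point series are Laurent polynomials in $x$ with the symmetry (2). For $\gamma=u_\pm$, by \eqref{twisted product}, they are polynomials in $v(1\pm x)^2/x$ without constant term, and only $e_\pm,u_\pm$ occur. So Step 2 applies. The unstable cases follow from the divisor equation for $H$.
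\end{proof}

\subsection{From local to global}
\begin{proof}[Proof of Theorem~\ref{thm:reflection}]
Suppose that we glue good series and classes independent of $x$, and that no marked point of a stable good factor is forgotten. Then the degree of the result is at least the sum of the degrees of the good factors. Hence the result is good.

Apply Lemma~\ref{lemma:triangular} to $(P,H)$. The series of the cap involve only $v$, and the series $\Abs$ are good by Proposition~\ref{prop:local}. By induction, all series $\Rel$ of $(P,H)$ are good.

Now degenerate $Y^\vee$ to the normal cone of $B$. The central fiber is $Y^\vee\cup P$, where $B\subset Y^\vee$ is glued to $H\subset P$. We lift $1$ to $(1,1)$, the class $B$ to $(0,B)$, and a class $\gamma\in B^\perp$ or $\gamma=\pt$ to $(\gamma,0)$. Then $\rho$ acts only on the side of $P$. By \eqref{alpha on B} and Section~\ref{subsec:torsion}, the sign affects only the side of $Y^\vee$.

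A pair of classes $(\beta_1,dH+iB)$ with $\beta_1\cdot B=d$ contributes to $e(\beta\cdot z)x^i$, where $\beta=\beta_1+dB\in B^\perp$. For fixed $\beta$ the class $\beta_1$ is effective for only finitely many $d$. So the coefficient of $e(\beta\cdot z)$ is a finite sum of terms glued from good series of $(P,H)$ and classes of $(Y^\vee,B)$ which do not depend on $x$.

Since $c_1(Y^\vee)=0$, an unmarked genus $0$ component in $Y^\vee$ with $\ell$ relative points of total contact order $d'$ has virtual dimension at most $\ell-d'-1<0$. So such components do not occur, and no marked point on the side of $P$ is forgotten. The coefficient is therefore good. Since it lies in $H^{2k}(\Mbar_{g,n})$, this is the claim.
\end{proof}

\section{Convergence and modularity}\label{sec:convergence}

\subsection{Automatic convergence}
\begin{prop}\label{prop:convergence}
Let $G=\sum_{\beta\in L}c(\beta)e(\beta\cdot z)$ be a formal series with values in $r$-linear forms, supported on the closed positive cone. Assume:
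\begin{enumerate}[itemsep=0pt]
\item[(a)] $c(h\beta)=h\,c(\beta)$ for all $h\in\mathrm{O}^+(L)$;
\item[(b)] each $G_m$ converges on $\{\im\tau>0\}$, and $G_m|_k\gamma=G_m$ for all $\gamma\in\Gamma_0(2)$;
\item[(c)] the Fourier expansion of each $G_m|_k\sS$ is supported on the closed positive cone.
\end{enumerate}
Then $c(\beta)$ grows at most polynomially. In particular, $G$ converges on $\CD$.
\end{prop}
\begin{proof}
Fix a norm on $r$-linear forms. The constants $C,A$ below do not depend on $m$. The components of $G_0$ are holomorphic modular forms for $\Gamma_0(2)$, so $c(df)$ grows polynomially in $d$.

Let $m\geq1$. For $\beta=ms+df+\lambda$ put $n(\beta)=\beta^2/2m$ and $\widetilde c(\beta)=t_{-\lambda/m}\,c(\beta)$. Note that $t_{-\lambda/m}\beta=ms+n(\beta)f$. The points with $\im\tau>0$ and $(\im z)^2=0$ are the points $z=t_a(\tau s+\sigma f+b)$ with $a,b,\sigma$ real. They form an $\SL_2(\BR)$-invariant set, on which
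\begin{equation}\label{expansion}
\widetilde G_m(z)=\sum_{\beta\cdot f=m}t_{\lambda/m-a}\,\widetilde c(\beta)\ e\big(m\sigma+(\lambda-ma)\cdot b\big)\ q^{\,n(\beta)+|\lambda-ma|^2/2m}.
\end{equation}
Here $|\lambda|^2=-\lambda^2$. Let $N_m(\tau)$ be the supremum of $\|\widetilde G_m(z)\|$ over $a,b,\sigma$. It is locally bounded, by periodicity in $a$ and $b$. Define $N_m^\vee$ in the same way from $G_m|_k\sS$. All exponents of $q$ in \eqref{expansion} are non-negative, and by (c) the same is true for $G_m|_k\sS$. By the maximum principle, $N_m$ and $N_m^\vee$ are bounded on each half plane $\im\tau\geq y$ by their suprema on its boundary.

\emph{Step 1: A bound for all coefficients.} Choose $0<y_0\leq1$ with two properties. First, the $\Gamma_0(2)$-translates of $\{\im\tau\geq y_0\}$ and of $\sS\{\im\tau\geq1\}$ cover the upper half plane. Second, $\sS$ maps the segment $i+[0,\frac12]$ into $\{\im\tau\geq y_0\}$. Put
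\[ M_m=\sup_{\im\tau=y_0}N_m(\tau),\qquad K=|k|+r. \]
The function $N_m^\vee$ has period $\frac12$, so \eqref{intertwine} gives $N_m^\vee\leq CM_m$ on $\{\im\tau\geq1\}$.

Any $\tau$ with $y=\im\tau\leq1$ can be written as $\gamma\tau'$. Here either $\gamma\in\Gamma_0(2)$ and $\im\tau'\geq y_0$, or $\gamma\in\Gamma_0(2)\sS$ and $\im\tau'\geq1$. The lower left entry of $\gamma$ is an integer, so $\im\tau'\leq1/y$. Hence $y_0\leq|j(\gamma,\tau')|^2\leq y^{-2}$, and \eqref{intertwine} gives $N_m(\tau)\leq Cy^{-K}M_m$. Take $a=\lambda/m$ and $y=1/(1+n(\beta))$ in \eqref{expansion}, and extract the Fourier coefficient. We obtain
\begin{equation}\label{Hecke} \|\widetilde c(\beta)\|\leq C(1+n(\beta))^KM_m. \end{equation}

\emph{Step 2: Small coefficients control $M_m$.} Estimate \eqref{expansion} termwise at $\im\tau=y_0$. For fixed $\lambda$ the numbers $n(\beta)$ run through a coset of $\BZ$, and the Gaussian sum over $\lambda$ is $O(m^4)$. Using \eqref{Hecke} for the terms with $n(\beta)>\sqrt m$, we find
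\[ M_m\leq Cm^4\Big(\sup_{n(\beta)\leq\sqrt m}\|\widetilde c(\beta)\|+e^{-\pi y_0\sqrt m}M_m\Big). \]
For large $m$ the last term can be absorbed into the left side.

\emph{Step 3: Small coefficients have smaller index.} Let $\beta\cdot f=m$ and $n(\beta)\leq\sqrt m$.

Suppose first that $\beta^2>0$. By \cite[Cor.~2.7.1]{CD} there is a primitive isotropic $f'$ with $0<\beta\cdot f'\leq\sqrt{\beta^2}$. Hence $\beta$ is equivalent under $\mathrm{O}^+(L)$ to a class $\beta'$ with
\[ 1\leq m'=\beta'\cdot f\leq\sqrt2\,m^{3/4}. \]
By (a) we have $\widetilde c(\beta)=h\,\widetilde c(\beta')$ for a real isometry $h$ which maps $m's+n(\beta')f$ to $ms+n(\beta)f$. A vector $w$ of positive square defines the positive definite form $v\mapsto2(v\cdot w)^2/w^2-v^2$, and $h$ identifies the forms of these two vectors. So the norm of $h$ is bounded by a power of $m$. With \eqref{Hecke} we get $\|\widetilde c(\beta)\|\leq Cm^AM_{m'}$.

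If $\beta^2=0$, then $\beta$ is equivalent to $df$ for a divisor $d$ of $m$. Thus $\widetilde c(\beta)=h\,c(df)$ for a real isometry $h$ with $h(f)=\frac md s$. By (a) the tensor $c(df)$ is fixed by all integral $t_\lambda$, and hence by all $t_a$. For a suitable $a$, the isometry $ht_a$ preserves the span of $s,f$, and so has norm $O(m)$. Hence $\|\widetilde c(\beta)\|\leq Cm^A$.

Combining Steps 2 and 3, and increasing $A$, we have for all large $m$
\[ M_m\leq m^A\max\big(1,\ \max_{1\leq m'\leq m^{4/5}}M_{m'}\big). \]
By induction $M_m=O(m^{5A})$. The claim now follows from \eqref{Hecke}.
\end{proof}

\subsection{Proof of the main theorem}
\begin{prop}\label{prop:modular}
Let $G\in\CT_{k,r}$ with $\sL G=0$. Then $A=\Phi^kG$ is a holomorphic modular form for $\Gamma$ of weight $5k$ and character $\chi^k$.
\end{prop}
\begin{proof}
The series $A$ satisfies conditions (a) and (b) of Proposition~\ref{prop:convergence}, by monodromy and Lemma~\ref{lemma:slash}. The same lemma shows that $A_m|_{5k}\sS$ is the $m$-th term of
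\[ A^\vee=(\Phi^\vee)^kG^\vee,\qquad\Phi^\vee=\Phi|_4\sS. \]
We claim that $A^\vee$ is supported on the closed positive cone.

By \eqref{conjugation} and the Koecher principle, $\Phi^\vee$ is supported on classes of $H^2(R,\BZ)$ in the closed positive cone. Such classes are effective by Riemann--Roch. Moreover $\Phi^\vee$ is anti-invariant under $\rho$. In the expansion of Theorem~\ref{thm:reflection}, its coefficients are therefore Laurent polynomials which change sign under $x\mapsto x^{-1}$. So they are divisible by $1-x^2$.

By Theorems~\ref{thm:duality} and~\ref{thm:reflection}, the dual of a potential of weight $k'$ is supported on effective classes of $R$. Its coefficients are Laurent polynomials divided by $(1-x^2)^{k'}$, and they are symmetric under $\rho$. These properties pass to products and contractions, and hence to $G^\vee$. Here each coefficient of a product is a finite sum, because the projection of an effective class to $B^\perp$ is effective on the blow-down of $B$.

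It follows that the coefficients of $A^\vee$ are Laurent polynomials. Their symmetry is then an identity of formal Fourier series:
\begin{equation}\label{formal symmetry} A^\vee|\rho=(-1)^kA^\vee. \end{equation}

By \eqref{conjugation} the series $A^\vee$ is also invariant under all $t_{2\lambda}$. The sections of $R$ have the classes $t_{2\lambda}B$. So the support of $A^\vee$ is a set of effective classes which is invariant under the reflections in all sections. In each orbit choose a class $\beta$ of minimal degree with respect to an ample divisor. Then $\beta$ meets every section non-negatively. Since $R$ is general, the sections are its only curves of negative square. Hence $\beta$ is nef, and the whole orbit lies in the closed positive cone. This proves the claim.

By Proposition~\ref{prop:convergence}, the series $A$ converges on $\CD$. The Fourier expansion of $A|_{5k}\sS$ is $A^\vee$. So \eqref{formal symmetry} and \eqref{conjugation} give $A|_{5k}\iota=(-1)^kA$. Moreover $A$ is invariant under $L\rtimes\mathrm{O}^+(L)$, and under $-1$ because $k\equiv r$ mod $2$. We conclude by Lemma~\ref{lemma:generators}.
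\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $\sF=\sum_iG^{(i)}(\xi,\ldots,\xi,-)$ as in Lemma~\ref{lemma:Taylor}. By Proposition~\ref{prop:modular}, the series $A_i=\Phi^{k-i}G^{(i)}$ are holomorphic modular forms. This proves (iii). Since $\Phi\,\xi$ is holomorphic, it also proves (i).

From $\sL G^{(i)}=0$ and $\sL_\lambda\xi=\lambda$ we get
\[ \exp(\sL_\nu)\sF=\sum_iG^{(i)}(\xi+\nu,\ldots,\xi+\nu,-). \]
The function $|\Phi|^2((\im z)^2)^4$ is $\Gamma$-invariant. Hence
\[ \xi+\nu=-\frac1{16\pi\sqrt{-1}}\,\partial\log\Big(|\Phi|^2\big((\im z)^2\big)^4\Big) \]
is invariant in weight $1$. Each $G^{(i)}$ is invariant in weight $k-i$, and (ii) follows.
\end{proof}

\end{document}
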